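\documentclass[11pt]{amsart}
\usepackage[a4paper,centering,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polynomial bounds for free subgroups and escape]{Polynomial bounds for free subgroups and for escape from subvarieties in linear groups}
\author{Claude}
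\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subseteq\GL_n(K)$ be a finite symmetric set containing the identity. We prove that $S^k$ contains two free generators of a free group for some
\[k\leq n^{C},\]
with $C$ an absolute constant, whenever $K$ has positive characteristic and $\langle S\rangle$ is not virtually solvable. The same holds for every Zariski-dense subgroup of $\SL_n(K)$, $n\geq3$, with $K=\Q$ or any totally real number field. The bound is optimal up to the value of $C$.

That $k$ can be bounded in terms of $n$ alone is Breuillard's strong Tits alternative. No polynomial bound appears to have been known.

As consequences, these groups have exponential growth rate at least $1+n^{-O(1)}$ for every generating set, and a Zariski-dense such subgroup of an almost simple group $G$ escapes from any subvariety of degree $D$ in $n^{O(1)}\log(2D\deg G)$ steps.
\end{abstract}

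\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

Many arguments about growth in linear groups begin by finding short products of the generators that are in general position. Two statements of this kind are basic. Let $S\subseteq\GL_n(K)$ be finite, with $e\in S=S^{-1}$, and write $S^k$ for the set of products of $k$ elements of $S$. A {\em uniform Tits alternative} says that
\begin{equation}\label{eq:tits}
S^k\text{ contains a free pair,}
\end{equation}
that is, two elements that freely generate a free group. An {\em escape} statement says, for a variety $V$ not containing $\langle S\rangle$, that
\begin{equation}\label{eq:esc}
S^k\not\subseteq V.
\end{equation}
In both cases one wants a bound on $k$ that does not depend on $S$ or $K$. This paper is about the way $k$ depends on $n$.

\subsection{Context: Uniform growth and escape}

\subsubsection{Infinite linear groups}
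Tits \cite{Tits} proved that a finitely generated linear group is either virtually solvable or contains a free pair. Eskin, Mozes and Oh \cite{EMO} showed that in characteristic zero a group of the second kind has uniform exponential growth, and they introduced escape from subvarieties for the purpose. Breuillard and Gelander \cite{BG08} obtained \eqref{eq:tits} in every characteristic, with $k$ depending on the group but not on its generators.

Breuillard \cite{Br08} then proved \eqref{eq:tits} with $k$ depending only on $n$. Over number fields this rests on his height gap theorem \cite{Br11}, of which Chen, Hurtado and Lee \cite{CHL} later gave a second proof. Becker and Breuillard \cite{BB1} extended the resulting uniform spectral gap to actions on homogeneous spaces, and applied it to expansion in finite groups \cite{BB2}.

The constants in these results have to degrade as $n$ grows. Grigorchuk and de la Harpe \cite{GH} found linear groups with growth rates tending to $1$, and Sauer and Schesler \cite{SS} have recently studied this decay for elementary linear groups. As far as we know, no bound polynomial in $n$ was available for \eqref{eq:tits}, even for subgroups of $\SL_n(\Z)$ or $\SL_n(\F_p[t])$.

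\subsubsection{Finite groups of Lie type}
Escape is also an ingredient of the product theorems of Helfgott \cite{Hel08}, Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS}. Bajpai, Dona and Helfgott \cite{BDH21,BDH} made the dependence of these arguments on the rank explicit, with Babai's conjecture on diameters in view. Their escape bound is $k=2D^{d+1}$ for a variety of dimension $d$ and degree $D>1$ \cite[Prop.~2.15]{BDH}. It is the source of the exponential dependence on $n^2$ in the lengths of the products in their dimensional estimates. They thus lowered the known dependence on the rank from towers of exponentials to one or two exponentials. This leaves the question of when it can be made polynomial.

\subsection{Results. Dependency on the rank.}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $K$ be a field, let $S\subseteq\GL_n(K)$ be a finite set with $e\in S=S^{-1}$, and let $\Gamma=\langle S\rangle$. Assume one of the following.
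\begin{enumerate}[(i)]
\item\label{it:p} $K$ has positive characteristic, and $\Gamma$ is not virtually solvable.
\item\label{it:tr} $K$ has characteristic zero, the Zariski closure of $\Gamma$ is connected and almost simple, and some element of $\Gamma$ has transcendental trace.
\item\label{it:real} $K$ has characteristic zero, $n\geq3$, $\Gamma$ is Zariski-dense in $\SL_n$, and the traces of its elements are totally real algebraic numbers.
\end{enumerate}
Then $S^k$ contains a free pair for some $k\leq n^C$.
\end{theorem}

{\em Remarks on the statement.}
Case \eqref{it:p} is the full Tits alternative in positive characteristic. Case \eqref{it:real} includes every generating set of $\SL_n(\Z)$ and of each of its finitely generated Zariski-dense subgroups. The bound does not depend on $|S|$, on the entries of the matrices, or on the degree of the trace field. The constant $C$ is effective, but we do not compute it. It cannot be less than $1$ (\S\ref{se:sharp}).

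For a Zariski-dense subgroup of $\SL_n$ over an arbitrary number field, we get a polynomial bound in terms of the height of one eigenvalue (Theorem~\ref{th:height}). We do not prove a polynomial bound for all linear groups in characteristic zero. Nor do we prove Babai's conjecture: the method uses absolute values, which finite fields lack. See \S\ref{se:left}.

\smallskip
{\em Remarks on the method of proof.}
As in \cite{Br08}, we use the product formula to choose a place, and we finish by playing ping-pong there. The ping-pong itself follows Tits \cite{Tits} and Breuillard and Gelander \cite{BG03}. A direct execution of this plan loses exponential factors twice: in escaping from varieties of large degree, and in passing to an exterior power. We avoid these losses in three steps.

(a) We prove non-amenability first, without any ping-pong (\S\ref{se:exp}). If $w$ is a matrix, the function $j\mapsto\log|w^jx|$ is convex up to a bounded error. It has a definite corner when $x$ has sizable components on both sides of a gap in the spectrum of $w$. Moving $x$ to such a position is a condition of degree $2$, which can be met in polynomially many steps by linear algebra. The outcome is that vectors expand on average, in the spirit of Furstenberg \cite{Fur}. This rules out almost invariant measures.

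(b) Non-amenability implies that orbits of subvarieties grow exponentially. Inserted into the argument of \cite{EMO}, this gives escape in a number of steps logarithmic in the degree (\S\ref{se:escape}).

(c) Ping-pong needs certain minors to be not too small, and the subspaces involved can have exponentially large algebraic degree. So Liouville's inequality is of no use. We apply the product formula to a single interpolation determinant instead, as in the method of Bombieri and Pila \cite{BP}. This bounds all polynomials of a given degree from below at once (\S\ref{se:place}). Step (b) is what makes the determinant non-zero.

\subsection{Applications}

\begin{theorem}\label{th:escape}
There is an absolute constant $C$ with the following property. Let $S$ satisfy the hypotheses of Theorem~\ref{th:main}, and suppose that $\langle S\rangle$ is Zariski-dense in a connected almost simple group $G\leq\GL_n$.
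\begin{enumerate}[(a)]
\item If $G(\overline K)$ acts on a set $\Omega$, and all stabilizers are proper closed subgroups, then $|SE|\geq(1+n^{-C})|E|$ for every finite $E\subseteq\Omega$.
\item If $V\subseteq\Mat_n$ is a variety of degree $D$ that does not contain $G$, then $S^k\not\subseteq V$ for some $k\leq n^C\log(2D\deg G)$.
\end{enumerate}
\end{theorem}

For these groups, part (b) replaces the bound $2D^{d+1}$, in which $d$ can be of order $n^2$, by one that is polynomial in $n$ and logarithmic in $D$. With constants depending on $n$ in an unspecified way, statements like (a) are in \cite{BB1}.

Theorem~\ref{th:main} gives at once $|S^m|\geq2^{\lfloor m/n^C\rfloor}$ for all $m$. This passes to finite quotients in the usual range. Suppose that $S\subseteq\SL_n(\Z)$, $n\geq 3$, generates a Zariski-dense subgroup and has entries bounded by $B$. The entries of $S^m$ are bounded by $(nB)^m$. Hence the image of $S^m$ in $\SL_n(\F_p)$ has at least $2^{\lfloor m/n^C\rfloor}$ elements whenever $p>2(nB)^m$.

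\section{Basic tools and preliminaries}\label{se:prelim}

\subsection{Conventions}
Generating sets are finite and symmetric, and contain $e$. From \S\ref{se:settings} on we work with matrices of size $N\geq2$. We write $X\lesssim Y$ if $X\leq N^CY$ for an absolute constant $C$, and $O^*(Y)$ for a quantity whose absolute value is $\lesssim Y$.

We often use the following observation. If $\Gamma=\langle S\rangle$ lies in an algebra of dimension $m$, then $S^m$ and $\Gamma$ have the same linear span, because the span of $S^j$ grows strictly until it becomes constant. This is also the span of the Zariski closure of $\Gamma$.

Let $\nu$ be a countably supported probability measure on a set on which $\Gamma$ acts. Put
\[\partial(\nu)=\max_{s\in S}\|s\nu-\nu\|_1 .\]
Then $\|g\nu-\nu\|_1\leq j\,\partial(\nu)$ for $g\in S^j$. Let $\kappa(S)$ be the infimum of $\partial(\nu)$ over all probability measures on $\Gamma$ itself.

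\begin{lemma}\label{le:free}
If $S^j$ contains a free pair $a,b$, then $\kappa(S)\geq1/j$.
\end{lemma}

\begin{proof}
Choose representatives for the right cosets of $\langle a,b\rangle$. For each of the four letters $c\in\{a^{\pm1},b^{\pm1}\}$, let $X_c$ be the set of products of a reduced word beginning with $c$ and a representative. These sets are disjoint, and $\Gamma=X_a\cup aX_{a^{-1}}$. So $\nu(X_a)+\nu(X_{a^{-1}})\geq1-\frac12\|a\nu-\nu\|_1$, and likewise for $b$. Adding gives $\|a\nu-\nu\|_1+\|b\nu-\nu\|_1\geq2$.
\end{proof}

\subsection{Degrees}\label{se:degrees}
The degree of an affine variety is the sum of the degrees of its irreducible components. We need three standard facts.
\begin{enumerate}[(D1)]
\item The intersection of a variety $X$ with any family of hypersurfaces of degree at most $d$ has at most $\deg(X)d^{\dim X}$ irreducible components \cite[Prop.~2.3]{HS}.
\item A variety of degree $D$ that does not contain $X$ lies in a hypersurface of degree at most $D$ that does not contain $X$ \cite[Lem.~2.6]{BDH}.
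\item If $f$ is given by polynomials of degree at most $d$, then $\overline{f(X)}$ has degree at most $\deg(X)d^{\dim X}$ \cite[Lem.~2.3]{BDH}.
\end{enumerate}

\subsection{Two settings}\label{se:settings}
Let $K$ be a number field, or a finite extension of $\Bbbk(t)$ with $\Bbbk$ algebraically closed. It has absolute values $|\cdot|_v$ and weights $n_v>0$ satisfying the product formula
\[\sum_v n_v\log|x|_v=0\qquad(x\in K^*).\]
For a number field, $|\cdot|_v$ extends one of the usual absolute values of $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. For a function field, $|x|_v=e^{-\mathrm{ord}_vx}$ and $n_v=1$. Let $\eps_v=1$ if $v$ is archimedean, and $\eps_v=0$ otherwise. Then $\sum_vn_v\eps_v$ equals $1$ for a number field and $0$ for a function field.

For $S\subseteq\SL_N(K)$, put $\ell=2N^2+1$ and
\[\Lambda_v=\max\{\log|\lambda|_v:\lambda\text{ an eigenvalue of an element of }S^\ell\},\qquad h(S)=\sum_vn_v\Lambda_v .\]
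Note that $\Lambda_v\geq0$. We will reduce Theorem~\ref{th:main} to the following two settings. In both, $S\subseteq G(K)$ generates a Zariski-dense subgroup $\Gamma$ of $G$.
\begin{itemize}
\item[(F)] $K$ is a finite extension of $\Bbbk(t)$. The group $G\leq\SL_N$ is connected, almost simple, defined over $\Bbbk$, irreducible on $\Bbbk^N$, and has $\deg(G)\leq(8N^2)^{N^2}$. Some element of $\Gamma$ has trace outside $\Bbbk$.
\item[(N)] $K$ is a number field, $G=\SL_N$, and $h(S)\geq1$.
\end{itemize}

\subsection{Local tools}\label{se:local}
Fix a place $v$, and drop it from the notation. Let $F$ be an algebraic closure of $K_v$. On $F^N$ we use the maximum norm if $\eps=0$ and the Euclidean norm if $\eps=1$. Operator norms are written $\|\cdot\|$.

If $\eps=0$, let $\mathcal O$ be the valuation ring of $F$ and put $\mathcal K=G(\mathcal O)$. In this case every subspace of $F^N$ has an orthonormal basis (one that identifies its norm with the maximum norm), and such a basis extends to one of $F^N$. If $\eps=1$, put $\mathcal K=\SU(N)$.

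We may assume that $G$ has a maximal torus $T$ consisting of diagonal matrices, defined over $\Bbbk$ in setting (F). The Cartan decomposition
\begin{equation}\label{eq:cartan}
G(F)=\mathcal K\,T(F)\,\mathcal K
\end{equation}
holds in all cases. For $\eps=0$, apply \cite[\S4.4]{BT} over the finite extensions of $K_v$.

\subsubsection{Polynomial functions}
Let $R_d$ be the $F$-vector space of functions on $G$ given by homogeneous polynomials of degree $d$ in the matrix entries. Fix a basis of $R_d$ consisting of monomials; in setting (N), it consists of all monomials of degree $d$. Let $H(f)$ be the largest absolute value of a coordinate of $f\in R_d$.

For $1\leq m<N$, a {\em basic module} $W$ is a composition factor of the $G$-module $\bigwedge^m\Bbbk^N$, with scalars extended to $F$, in setting (F). In setting (N) it is $\bigwedge^mF^N$. In particular, $F^N$ is a basic module. We norm $W$ using a basis of $T$-weight vectors defined over $\Bbbk$, or the standard basis, respectively. Then $\mathcal K$ acts on $W$ by isometries, and the norm of $g\in G(F)$ on $W$ is at most $\|g\|^m$.

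\begin{lemma}\label{le:coeff}
\begin{enumerate}[(a)]
\item If $f_1\in R_{d_1}$ and $f_2\in R_{d_2}$, then
\[H(f_1f_2)\geq e^{-\eps N^2(d_1+d_2)}H(f_1)H(f_2).\]
\item Let $W$ be a basic module, and let $x\in W$ and $\phi\in W^*$ have norm $1$. Each of the two functions $f(g)=\phi(g^{\pm1}x)$ lies in some $R_d$ with $d<N$, and satisfies $\log H(f)\geq-O^*(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions in (b) are linear combinations of minors of $g$ of size $m$ and $N-m$, respectively, since $\det g=1$.

Let $\eps=0$. A function $f$ has $H(f)=1$ exactly when its coordinates are integral and its reduction is a non-zero function on $G$ over the residue field. Over that field, $G$ is an irreducible variety and $W$ is an irreducible module. The first fact gives (a), and the second gives (b).

Let $\eps=1$. Then (a) is Gelfond's inequality \cite[Lem.~1.6.11]{BoG}. For (b), Schur orthogonality says that the mean of $|f|^2$ on $\SU(N)$ is $1/\dim W\geq2^{-N}$. On the other hand, $|f|\leq N^{2N}H(f)$ on $\SU(N)$.
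\end{proof}

\subsubsection{Powers of a matrix}

\begin{lemma}\label{le:powers}
Let $w\in\SL_N(F)$ with $\|w^{\pm1}\|\leq e^B$, where $B\geq\eps$. Let $M\geq1$ be an integer and $x\in F^N$.
\begin{enumerate}[(a)]
\item Let $r>0$ and $0<\theta\leq1$. If $\eps=1$, assume that $\bigl|\log|\lambda|-\log r\bigr|\geq\theta$ for all eigenvalues $\lambda$ of $w$. Let $\pi_>$ and $\pi_\leq$ be the spectral projections of $w$ for $|\lambda|>r$ and $|\lambda|\leq r$. Then
\[|\pi_>x|\leq e^Dr^{-M}|w^Mx|,\qquad|\pi_\leq x|\leq e^Dr^M|w^{-M}x|,\]
where $D\lesssim B+\eps\log(2M/\theta)$.
\item We have $|x|^2\leq e^D|w^Mx|\,|w^{-M}x|$, where $D\lesssim B+\eps\log 2M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V_>$ and $V_\leq$ be the images of the projections. We first bound $\|\pi_>\|$, and may assume that both spaces are non-zero. Let $P$ be the characteristic polynomial of $w$ on $V_\leq$. Then $\pi_>=(P(w)|_{V_>})^{-1}P(w)$.

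For each root $\mu$ of $P$, the operator $w-\mu$ has norm at most $2^\eps e^B$. Its eigenvalues on $V_>$ have absolute value at least $(\theta/2)^\eps e^{-B}$. An invertible operator $A$ on a subspace of dimension $j$ satisfies $\|A^{-1}\|\leq\|A\|^{j-1}/|\det A|$. Therefore $\log\|\pi_>\|\lesssim B+\eps\log(2/\theta)$. The same bound holds for $\pi_\leq=1-\pi_>$.

Now let $u$ be the restriction of $rw^{-1}$ to $V_>$. If $V_>\neq0$, then $r\leq e^B$, so $\|u\|\leq e^{2B}$. The eigenvalues $\mu_1,\dots,\mu_j$ of $u$ have absolute value at most $1$. Newton's interpolation formula and the Cayley--Hamilton theorem give
\[u^M=\sum_{0\leq i<j}c_i(u-\mu_1)\cdots(u-\mu_i),\]
where $c_i$ is the sum of the $\binom Mi$ monomials of degree $M-i$ in $\mu_1,\dots,\mu_{i+1}$. Hence $\log\|u^M\|\lesssim B+\eps\log2M$. Since $\pi_>x=r^{-M}u^M\pi_>w^Mx$, the first inequality follows. The second is proved in the same way, using $r^{-1}w$ on $V_\leq$.

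(b) Let $x\neq0$, and define $r$ by $r^{2M}=|w^Mx|/|w^{-M}x|$. If $\eps=1$, change $\log r$ by at most $1/M$ so that the hypothesis of (a) holds with $\theta=1/(2NM)$. Apply (a) to $x=\pi_>x+\pi_\leq x$.
\end{proof}

\section{Choosing a place}\label{se:place}

In this section we are in setting (F) or (N), and $h=h(S)$. We look for a place at which one eigenvalue controls every other quantity of interest, up to polynomial factors. The first step is to conjugate $S$, place by place, into matrices of small norm.

\begin{lemma}\label{le:base}
We have $h>0$. There are numbers $L_v\geq\Lambda_v+\eps_v$, almost all zero, with $\sum_vn_vL_v\lesssim h$, and elements $\gamma_v\in G(\overline{K_v})$ such that
\[\log\|\gamma_vs\gamma_v^{-1}\|_v\leq L_v\qquad\text{for all }s\in S.\]
\end{lemma}

\begin{proof}
By Burnside's theorem, $\Gamma$ spans $\Mat_N(K)$. Choose a basis $y_1=e,y_2,\dots,y_{N^2}$ in $S^{N^2}$, and let $\beta=\det(\tr y_iy_j)\in K^*$. For $s\in S$, write $sy_i=\sum_jc_{ij}(s)y_j$. By Cramer's rule, $\beta c_{ij}(s)$ is a determinant of size $N^2$ whose entries are traces of elements of $S^\ell$.

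Suppose that $h=0$. Then we are in setting (F), and these traces have no poles, so they lie in $\Bbbk$. So do the $c_{ij}(s)$. Thus $\Gamma$ lies in the $\Bbbk$-span of the $y_i$, and all its traces lie in $\Bbbk$, contrary to assumption. Hence $h>0$.

Write $\log^-z=\max(0,-\log z)$, and put $J_v=\Lambda_v+\eps_v+\log^-|\beta|_v$. We have $\log|\beta|_v\lesssim\Lambda_v+\eps_v$ and $\sum_vn_v\eps_v\leq h$. By the product formula, $\sum_vn_vJ_v\lesssim h$. Also $\log|c_{ij}(s)|_v\lesssim J_v$.

Fix $v$ and a non-zero $x_0\in F^N$. Give $F^N$ the quotient norm for the surjection $(c_i)\mapsto\sum_ic_iy_ix_0$ from $F^{N^2}$. In this norm, every $s\in S$ has operator norm at most $e^{O^*(J_v)}$. The new norm is Euclidean if $\eps=1$, and its unit ball is a free $\mathcal O$-module if $\eps=0$. So there is $\gamma\in\GL_N(F)$ with
\begin{equation}\label{eq:glconj}
\log\|\gamma s\gamma^{-1}\|\lesssim J_v\qquad(s\in S).
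\end{equation}
After scaling, $\det\gamma=1$. In setting (N) we are done.

In setting (F), we must move $\gamma$ into $G(F)$. Let $\mathcal N=\SL_N(F)/\SL_N(\mathcal O)$, with base point $o$. The distance from $go$ to $g'o$ is defined to be $(\sum_i(\log|a_i|)^2)^{1/2}$, where the $a_i$ are the elementary divisors of $g^{-1}g'$. Any two points of $\mathcal N$ have a midpoint in $\mathcal N$. Any finitely many points lie in the Bruhat--Tits building of $\SL_N$ over a finite extension of $K_v$, which is a CAT(0) space \cite[\S3.2]{BT}. Hence the completion of $\mathcal N$ is CAT(0).

The orbit $G(F)o$ is closed under midpoints. Indeed, if $g^{-1}g'=k_1tk_2$ as in \eqref{eq:cartan}, then the midpoint of $go$ and $g'o$ is $gk_1t'o$, where $t'\in T(F)$ is a square root of $t$. So the closure of $G(F)o$ is convex. The nearest-point projection onto it is $G(F)$-equivariant and $1$-Lipschitz \cite[II.2.4]{BH}.

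By \eqref{eq:glconj}, $S$ moves $\gamma^{-1}o$ by $O^*(J_v)$. Projecting this point and approximating, we find for each $\eta>0$ an element $\gamma_v\in G(F)$ with $\log\|\gamma_vs\gamma_v^{-1}\|\leq O^*(J_v)+\eta$ for all $s\in S$. We need this only at the finitely many places where $S\not\subseteq G(\mathcal O)$; at the others, take $\gamma_v=e$. Choose $\eta$ so small that these errors add up to at most $h$.
\end{proof}

\begin{proposition}\label{pr:place}
Let $1\leq d_0\leq d\lesssim1$ and $k\lesssim1$ be integers. Suppose that $\dim R_d\lesssim\dim R_{d-d_0}$, and that no non-zero element of $R_d$ vanishes on $S^k$. Then there are a place $v$ with $\Lambda=\Lambda_v>0$, and a set $Y\subseteq S^k$ with $|Y|=\dim R_d$, such that the following hold after conjugation by an element of $G(F)$.
\begin{enumerate}[(a)]
\item $\eps\lesssim\Lambda$, and $\log\|s\|\lesssim\Lambda$ for all $s\in S$.
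\item For every $f\in R_{d_0}$, there is $y\in Y$ with $|f(y)|\geq e^{-O^*(\Lambda)}H(f)$.
\end{enumerate}
\end{proposition}

The dimension of $R_d$, and the condition on $S^k$, do not depend on the place. The number $\dim R_d$ is allowed to be exponentially large in $N$.

\begin{proof}
Let $f_1,\dots,f_m$ be the monomial basis of $R_d$; note that $\log m\leq2d\log N\lesssim1$. By hypothesis, there is a set $Y=\{y_1,\dots,y_m\}\subseteq S^k$ with
\[\Delta=\det(f_i(y_j))\in K^*.\]
Conjugating $Y$ by $\gamma\in G(\overline{K_v})$ multiplies $\Delta$ by the determinant of $\gamma$ acting on $R_d$. This determinant is $1$, because $G$ has no non-trivial characters. So Lemma~\ref{le:base} gives $\log|\Delta|_v\lesssim mL_v$ for every $v$. By the product formula,
\[\sum_vn_v\Bigl(L_v+\frac1m\log^-|\Delta|_v\Bigr)\lesssim h=\sum_vn_v\Lambda_v.\]
Hence there is a place with $\Lambda=\Lambda_v>0$ and
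\begin{equation}\label{eq:good}
L_v\lesssim\Lambda,\qquad|\Delta|_v\geq e^{-O^*(m\Lambda)}.
\end{equation}
Conjugate by $\gamma_v$. Then (a) holds.

Let $f\in R_{d_0}$ be non-zero, and put $\eta=\max_{y\in Y}|f(y)|/H(f)$. Identify $R_d$ with $F^m$ using the basis $(f_i)$. The evaluation map $R_d\to F^Y$ has determinant $\Delta$ and norm at most $e^{O^*(\Lambda)}$.

Consider the subspace $fR_{d-d_0}$. As $G$ is irreducible, it has dimension $m'=\dim R_{d-d_0}$. For $f'\in R_{d-d_0}$ and $y\in Y$, Lemma~\ref{le:coeff}(a) gives
\[|f(y)f'(y)|\leq\eta H(f)\,e^{O^*(\Lambda)}H(f')\leq\eta\,e^{O^*(\Lambda)}H(ff').\]
So evaluation has norm at most $\eta e^{O^*(\Lambda)}$ on this subspace. (If $\eps=1$, passing between the maximum and Euclidean norms costs a factor $\sqrt m=e^{O^*(\Lambda)}$.)

Extend an orthonormal basis of the subspace to one of $R_d$, and apply Hadamard's inequality. We get $|\Delta|\leq\eta^{m'}e^{O^*(m\Lambda)}$. Since $m\lesssim m'$, comparison with \eqref{eq:good} gives $\eta\geq e^{-O^*(\Lambda)}$.
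\end{proof}

\section{Non-amenability}\label{se:exp}

We remain in setting (F) or (N). First we record what a place given by Proposition~\ref{pr:place} provides in the way of dynamics.

\begin{lemma}\label{le:gap}
Suppose that $\Lambda>0$ and that Proposition~\ref{pr:place}(a) holds. There are an element $w\in S^\ell$, a $w$-invariant decomposition $F^N=V_+\oplus V_-$ into non-zero subspaces with projections $\pi_\pm$, and numbers $r_\pm>0$ with $r_+/r_-=e^{\Lambda/3N}$, such that
\begin{gather}
|\pi_+x|\leq e^Dr_+^{-M}|w^Mx|,\qquad|\pi_-x|\leq e^Dr_-^M|w^{-M}x|,\label{eq:gap}\\
|x|^2\leq e^D|w^Mx|\,|w^{-M}x|\label{eq:convex}
\end{gather}
for all $x\in F^N$ and $M\geq1$, where $D\lesssim\Lambda\log2M$.
\end{lemma}

\begin{proof}
Take $w\in S^\ell$ with an eigenvalue of absolute value $e^\Lambda$. As $\det w=1$, it also has one of absolute value at most $1$. So there is an open interval of length $\Lambda/N$ which contains none of the numbers $\log|\lambda|$ and has some of them on each side. Let $\log r_-<\log r_+$ divide this interval into three equal parts. Apply Lemma~\ref{le:powers} with $B\lesssim\Lambda$, with $r=r_\pm$ and with $\theta=\min(1,\Lambda/3N)$. If $\eps=1$, then $1/\theta\lesssim1$, because $\eps\lesssim\Lambda$.
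\end{proof}

\begin{proposition}\label{pr:kappa}
In settings (F) and (N), we have $\kappa(S)\geq N^{-C}$ for an absolute constant $C$.
\end{proposition}

\begin{proof}
The set $S^{N^4}$ has the same span as $G$ in $\mathrm{End}(F^N\otimes F^N)$. So no non-zero element of $R_2$ vanishes on it. Apply Proposition~\ref{pr:place} with $d_0=d=2$. It gives a place, and a set $Y\subseteq S^{N^4}$ with $|Y|\leq N^4$. Take $w$ as in Lemma~\ref{le:gap}.

For $g\in G(F)$ and non-zero $x\in F^N$, put $\sigma(g,x)=\log(|gx|/|x|)$. This depends only on the line through $x$. For an integer $M\geq1$, define
\[g_y=y^{-1}w^My,\qquad\Phi(x)=\sum_{y\in Y}\bigl(\sigma(g_y,x)+\sigma(g_y^{-1},x)\bigr).\]
We claim that there is $M\lesssim1$ such that
\begin{equation}\label{eq:drift}
\Phi(x)\geq\Lambda\qquad\text{for all }x\neq0.
\end{equation}

Let $|x|=1$. Each $y\in Y$ satisfies $\|y^{\pm1}\|\leq e^{O^*(\Lambda)}$. So the term of $\Phi(x)$ indexed by $y$ equals
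\begin{equation}\label{eq:term}
\log\bigl(|w^Myx|\,|w^{-M}yx|\bigr)+O^*(\Lambda).
\end{equation}
By \eqref{eq:convex}, every term is at least $-O^*(\Lambda\log2M)$.

Choose linear forms $\phi_+$ and $\phi_-$ of norm $1$ that vanish on $V_-$ and $V_+$, respectively. Then $|\phi_\pm(z)|\leq|\pi_\pm z|$ for all $z$. The function $f(g)=\phi_+(gx)\phi_-(gx)$ lies in $R_2$, and $H(f)\geq e^{-O^*(\Lambda)}$ by Lemma~\ref{le:coeff}. By Proposition~\ref{pr:place}(b), some $y\in Y$ has
\[|\pi_+yx|\,|\pi_-yx|\geq|f(y)|\geq e^{-O^*(\Lambda)}.\]
For this $y$, \eqref{eq:gap} shows that \eqref{eq:term} is at least $M\Lambda/3N-O^*(\Lambda\log2M)$. Since $|Y|\leq N^4$, we conclude that
\[\Phi(x)\geq\frac{M\Lambda}{3N}-O^*(\Lambda\log2M).\]
This proves \eqref{eq:drift}, with $M$ a sufficiently large fixed power of $N$.

Now take a probability measure on $\Gamma$. Push it forward, by an orbit map, to a measure $\nu$ on the set of lines in $F^N$. This does not increase $\partial$. The identity $\sigma(g^{-1},x)=-\sigma(g,g^{-1}x)$ gives
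\[\int\bigl(\sigma(g,x)+\sigma(g^{-1},x)\bigr)\,d\nu(x)=\int\sigma(g,x)\,d(\nu-g^{-1}\nu)(x).\]
Each $g_y$ lies in $S^j$ for some $j\lesssim1$. So $|\sigma(g_y,x)|\lesssim\Lambda$ and $\|\nu-g_y^{-1}\nu\|_1\lesssim\partial(\nu)$. Integrating \eqref{eq:drift}, we obtain $\Lambda\lesssim\Lambda\,\partial(\nu)$.
\end{proof}

\section{Escape from subvarieties}\label{se:escape}

In this section, $G\leq\GL_n$ is any connected almost simple group of dimension $\delta$ over an algebraically closed field, and we identify it with its group of points. The set $S\subseteq G$ generates a Zariski-dense subgroup $\Gamma$, and we assume that $\kappa=\kappa(S)>0$.

\begin{proposition}\label{pr:actions}
Let $G$ act on a set $\Omega$, with all stabilizers proper closed subgroups. Then $\partial(\nu)\geq\kappa/8\delta^2$ for every countably supported probability measure $\nu$ on $\Omega$. In particular, for every finite $E\subseteq\Omega$,
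\[|SE|\geq\Bigl(1+\frac{\kappa}{16\delta^2}\Bigr)|E|.\]
\end{proposition}

\begin{proof}
Suppose that $\partial(\nu)<\kappa/8\delta^2$. As $\kappa\leq2$, we have $\partial(\nu)\leq1/2\delta^2$. We first show that every non-trivial connected closed subgroup $P\leq G$ satisfies
\begin{equation}\label{eq:fix}
\nu(\Fix P)\leq1-\frac1{2\delta}.
\end{equation}

Let $P_i$ be the group generated by the conjugates $gPg^{-1}$ with $g\in S^i$. It is closed and connected. If $P_{i+1}=P_i$, then $P_i$ is normalized by $\Gamma$, hence by $G$, and so it equals $G$. Counting dimensions, we see that $P_\delta=G$, and that $G$ is generated by at most $\delta$ conjugates $gPg^{-1}$ with $g\in S^\delta$.

If \eqref{eq:fix} failed, each of these conjugates would fix a set of measure greater than $1-1/2\delta-\delta\,\partial(\nu)\geq1-1/\delta$. They would then have a common fixed point, which would be fixed by $G$. This proves \eqref{eq:fix}.

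Draw independent points $x_1,x_2,\dots$ with law $\nu$. As long as the common stabilizer of $x_1,\dots,x_i$ has positive dimension, \eqref{eq:fix} applies to its identity component. So the next point lowers its dimension with probability at least $1/2\delta$. The expected number of points needed to reach dimension zero is thus at most $2\delta^2$.

Let $j=4\delta^2$, and let $\Omega'\subseteq\Omega^j$ be the $G$-invariant set of tuples with finite stabilizer. By Markov's inequality, $\nu^{\otimes j}(\Omega')\geq1/2$. Conditioning $\nu^{\otimes j}$ on $\Omega'$ gives a measure $\nu'$ with $\partial(\nu')\leq2j\,\partial(\nu)<\kappa$.

Choose one point $\omega$ in each $\Gamma$-orbit in $\Omega'$, and define
\[\nu''(g)=\sum_\omega\frac{\nu'(g\omega)}{|\mathrm{Stab}_\Gamma(\omega)|}\qquad(g\in\Gamma).\]
This is a probability measure on $\Gamma$, and $\partial(\nu'')\leq\partial(\nu')<\kappa$. That contradicts the definition of $\kappa$.

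For the last assertion, take $\nu$ uniform on $E$, so that $\|s\nu-\nu\|_1=2|sE\setminus E|/|E|$.
\end{proof}

\begin{proposition}\label{pr:escape}
Let $f$ be a polynomial of degree $d\geq1$ on $\Mat_n$ that does not vanish identically on $G$. Then $f$ does not vanish identically on $S^k$, for some
\[k=O\bigl(\kappa^{-1}\delta^4\log(2d\deg G)\bigr).\]
\end{proposition}

\begin{proof}
Let $k_0$ be the least positive integer with $(1+\kappa/16\delta^2)^{k_0}>\deg(G)d^\delta$. Put
\[Z_i=\{x\in G:f(gx)=0\text{ for all }g\in S^{ik_0}\}.\]
Then $\dim Z_0<\delta$, and $gZ_{i+1}\subseteq Z_i$ for all $g\in S^{k_0}$. By (D1), each $Z_i$ has at most $\deg(G)d^\delta$ irreducible components.

Suppose that $Z_{i+1}$ is non-empty and has the same dimension as $Z_i$. Let $X$ be a component of $Z_{i+1}$ of that dimension. Every translate $gX$ with $g\in S^{k_0}$ is then a component of $Z_i$. Now $G$ acts by left translation on its non-empty proper irreducible subvarieties, with proper closed stabilizers. By Proposition~\ref{pr:actions}, there are at least $(1+\kappa/16\delta^2)^{k_0}$ such translates, which is too many.

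Hence the dimension drops at each step, and $Z_\delta$ is empty. In particular, $e\notin Z_\delta$, so we may take $k=\delta k_0$.
\end{proof}

\section{Free subgroups}\label{se:free}

\subsection{Ping-pong}
We return to settings (F) and (N). With escape available in every degree, we can use Proposition~\ref{pr:place} a second time.

\begin{lemma}\label{le:transv}
There are $k\lesssim1$ and a place with $\Lambda>0$ at which, after conjugation, Proposition~\ref{pr:place}(a) holds, along with the following. Let $W$ be any basic module. For $1\leq i\leq8$, let $x_i\in W$ and $\phi_i\in W^*$ have norm $1$, and let $\tau_i\in\{1,-1\}$. Then there is $y\in S^k$ with
\[|\phi_i(y^{\tau_i}x_i)|\geq e^{-O^*(\Lambda)}\qquad\text{for all }i.\]
\end{lemma}

\begin{proof}
Let $d_0=8N$. Since $1\leq\dim R_d\leq(d+1)^{N^2}$, the sequence $\dim R_{jd_0}$ cannot double at each of its first $CN^3$ steps, for $C$ large. So there is $d$ with $d_0\leq d\lesssim1$ and $\dim R_d\leq2\dim R_{d-d_0}$.

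We have $\dim G\leq N^2$ and $\log\deg G\lesssim1$. By Propositions~\ref{pr:kappa} and~\ref{pr:escape}, there is $k\lesssim1$ such that no non-zero element of $R_d$ vanishes on $S^k$. Thus Proposition~\ref{pr:place} applies.

Let $f$ be the product of the eight functions $\phi_i(g^{\tau_i}x_i)$ and of the power of the entry $g_{11}$ that brings the degree up to $d_0$. By Lemma~\ref{le:coeff}, $H(f)\geq e^{-O^*(\Lambda)}$. So $|f(y)|\geq e^{-O^*(\Lambda)}$ for some $y\in S^k$. Each factor of $f$ has absolute value at most $e^{O^*(\Lambda)}$ at $y$. Therefore each is at least $e^{-O^*(\Lambda)}$.
\end{proof}

\begin{theorem}\label{th:settings}
In settings (F) and (N), the set $S^j$ contains a free pair for some $j\lesssim1$.
\end{theorem}

\begin{proof}
Work at the place given by Lemma~\ref{le:transv}, and take $w$ as in Lemma~\ref{le:gap}. Let $M\geq1$ be an integer, to be chosen at the end. The implied constants below do not depend on $M$.

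Call an operator on a basic module {\em $\eta$-contracting with data $(x,\phi)$} if it has the form $c(x\otimes\phi+R)$, with $c\in F^*$, $|x|=|\phi|=1$ and $\|R\|\leq\eta$. Here $x\otimes\phi$ is the map $z\mapsto\phi(z)x$. Suppose that $a$ is such an operator and that $b,b'\in S^k$. Then $bab'$ is $\eta e^{O^*(\Lambda)}$-contracting, and its data are $bx$ and $\phi\circ b'$, rescaled to have norm $1$. The rescaling factors are $e^{O^*(\Lambda)}$.

\smallskip
{\em Step 1: a contracting element.}
Let $u=w^M$, and write $u=k_1tk_2$ as in \eqref{eq:cartan}. List the diagonal entries of $t$ so that $|t_1|\geq\dots\geq|t_N|$. Let $m=\dim V_+$.

By \eqref{eq:gap}, we have $|uz|\geq e^{-D}r_+^M|z|$ on $V_+$ and $|uz|\leq e^Dr_-^M|z|$ on $V_-$. Intersecting $k_2V_\pm$ with coordinate subspaces, we get $|t_m|\geq e^{-D}r_+^M$ and $|t_{m+1}|\leq e^Dr_-^M$. Thus
\begin{equation}\label{eq:eta}
\eta:=|t_{m+1}/t_m|\leq\exp\Bigl(-\frac{M\Lambda}{3N}+O^*(\Lambda\log2M)\Bigr).
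\end{equation}
We take $M$ large enough that $\eta<1$.

On the $m$-th exterior power, $t$ has the simple eigenvalue $t_1\cdots t_m$. Its other eigenvalues have absolute value at most $\eta|t_1\cdots t_m|$. Let $W$ be the basic module in which the top eigenvalue occurs. Since $\det t=1$ and $\eta<1$, we have $|t_1\cdots t_m|>1$. So $W$ is non-trivial, and $\dim W\geq2$. As $\mathcal K$ acts by isometries, $u$ is $\eta$-contracting on $W$. Write $u=c(x\otimes\phi+R)$. From now on, all operators act on $W$.

\smallskip
{\em Step 2: an element that contracts together with its inverse.}
Choose unit vectors $z,z'\in W$ with $u^{-1}z'=c'z$ and $|c'|=\|u^{-1}\|$. By Lemma~\ref{le:transv}, there is $y_0\in S^k$ with $|\phi(y_0^{\pm1}z)|\geq e^{-O^*(\Lambda)}$ for both signs. Put $a=uy_0u^{-1}$. Then
\[a^{\pm1}=c\bigl(x\otimes(\phi\circ y_0^{\pm1}u^{-1})+Ry_0^{\pm1}u^{-1}\bigr).\]
Evaluating at $z'$ shows that the linear form here has norm at least $e^{-O^*(\Lambda)}\|u^{-1}\|$. The last term has norm at most $\eta e^{O^*(\Lambda)}\|u^{-1}\|$. So $a$ and $a^{-1}$ are both $\eta e^{O^*(\Lambda)}$-contracting, with data $(x,\phi_+)$ and $(x,\phi_-)$, say.

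\smallskip
{\em Step 3: general position.}
By Lemma~\ref{le:transv}, choose $y_1\in S^k$ such that $|\phi_+(y_1x)|$ and $|\phi_-(y_1^{-1}x)|$ are at least $e^{-O^*(\Lambda)}$. Put $g=y_1a$. Up to rescaling, $g$ has data $(y_1x,\phi_+)$ and $g^{-1}$ has data $(x,\phi_-\circ y_1^{-1})$. Denote the rescaled data of $g^{\pm1}$ by $(x_\pm,\psi_\pm)$. Then $|\psi_+(x_+)|$ and $|\psi_-(x_-)|$ are at least $e^{-O^*(\Lambda)}$.

Next, choose $y_2\in S^k$ such that all eight numbers $|\psi_\pm(y_2^{\pm1}x_\pm)|$, with independent signs, are at least $e^{-O^*(\Lambda)}$. Put $g'=y_2gy_2^{-1}$.

Each of the four letters $\alpha\in\{g^{\pm1},g'^{\pm1}\}$ is now $\eta'$-contracting, with data $(x_\alpha,\phi_\alpha)$, and
\[|\phi_\alpha(x_\beta)|\geq\theta\qquad\text{whenever }\beta\text{ is not the letter }\alpha^{-1}.\]
Here $\eta'\leq\eta e^{O^*(\Lambda)}$ and $1\geq\theta\geq e^{-O^*(\Lambda)}$. Recall that $1\lesssim\Lambda$ if $\eps=1$. If $\eps=0$, we may arrange the same by replacing $|\cdot|$ with a power of itself, which scales $\Lambda$ and all our logarithmic estimates by a common factor. By \eqref{eq:eta}, we can therefore choose $M\lesssim1$ so that $\eta'\leq\theta^2/400$.

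\smallskip
{\em Step 4: freeness.}
Let $U_\beta(r)$ be the set of non-zero multiples of the vectors $x_\beta+\xi$ with $|\xi|\leq r$. If $|\xi|\leq\theta/2$ and $\beta\neq\alpha^{-1}$, then $|\phi_\alpha(x_\beta+\xi)|\geq\theta/2$. Hence
\[\alpha\,U_\beta(\theta/2)\subseteq U_\alpha(4\eta'/\theta)\subseteq U_\alpha(\theta/100).\]
If $g$ and $g'$ satisfied a non-trivial relation, they would satisfy a cyclically reduced one, say $\alpha_1\cdots\alpha_i=e$. Applying its letters from right to left would give $U_{\alpha_1}(\theta/2)\subseteq U_{\alpha_1}(\theta/100)$.

This inclusion is false. As $\dim W\geq2$, there is $\xi$ with $\theta/4\leq|\xi|\leq\theta/2$ whose distance from the line $Fx_{\alpha_1}$ is $|\xi|$. Suppose that $x_{\alpha_1}+\xi=c''(x_{\alpha_1}+\xi')$ with $|\xi'|\leq\theta/100$. Then $|c''|\leq2$, so that distance is at most $\theta/50$, a contradiction.

So $g,g'$ is a free pair. Both elements have length $O(M\ell+k)\lesssim1$.
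\end{proof}

\subsection{Main theorem}
It remains to pass from the hypotheses of Theorem~\ref{th:main} to the two settings.

\begin{proof}[Proof of Theorem~\ref{th:main} in cases \eqref{it:p} and \eqref{it:tr}]
Let $\mathbf H$ be the Zariski closure of $\Gamma$. Its identity component is not solvable. The adjoint group of the quotient of $\mathbf H^0$ by its radical is a product of at most $n$ simple groups, on which $\mathbf H$ acts by conjugation. Let $G_1$ be one factor.

The group of outer automorphisms of $G_1$ has order at most $6$. So the elements of $\Gamma$ that preserve $G_1$ and induce an inner automorphism on it form a subgroup $\Gamma_1$ of index at most $6n$. By Schreier's lemma, $\Gamma_1$ is generated by $S_1=S^{12n}\cap\Gamma_1$. The resulting homomorphism $\Gamma_1\to G_1$ has Zariski-dense image, since $\Gamma\cap\mathbf H^0$ is dense in $\mathbf H^0$.

Identify $G_1$ with a split adjoint group over the prime field. Let $G\leq\SL_N$ be its image in a non-trivial composition factor of its Lie algebra. This representation is absolutely irreducible, and $N\leq\dim G_1\leq n^2$. Put $\delta=\dim G\leq N^2$.

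Parametrize the big cell of $G_1$ by one coordinate for each root subgroup, together with the values of the simple roots on the torus and their inverses. The parameter space has degree at most $2^\delta$. The matrix entries on the Lie algebra are polynomials of degree at most $4\delta$ in these coordinates. By (D3), $\deg G\leq(8\delta)^\delta\leq(8N^2)^{N^2}$.

The image $\Gamma_2$ of $\Gamma_1$ in $G$ has entries in a finitely generated field $K'$. We claim that some trace $t$ of $\Gamma_2$ is transcendental over the prime field.

In case \eqref{it:p}, the traces would otherwise lie in a finite field. An element of an absolutely irreducible group is determined by finitely many traces, so $\Gamma_2$ would be finite, which it is not. In case \eqref{it:tr}, the representation is the adjoint one. If all its traces were algebraic, then the roots would take algebraic values on the semisimple part of every element of $\Gamma$. So would all weights, and the traces of $\Gamma$ would be algebraic. This proves the claim.

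Extend $t$ to a transcendence basis of $K'$. Let $\Bbbk$ be the algebraic closure of the field generated by the other elements of this basis. Then $\Bbbk K'$ is a finite extension of $\Bbbk(t)$, and $t\notin\Bbbk$. So the image of $S_1$ is in setting (F). Apply Theorem~\ref{th:settings}, and note that lifts of a free pair form a free pair.
\end{proof}

\begin{theorem}\label{th:height}
Let $S\subseteq\SL_n(\overline\Q)$ generate a Zariski-dense subgroup. Suppose that some element of $S^j$ has an eigenvalue of absolute logarithmic Weil height $\eta>0$. Then $S^k$ contains a free pair for some $k\leq n^Cj\lceil1/\eta\rceil$, where $C$ is absolute.
\end{theorem}

\begin{proof}
The set $S'=S^{j\lceil1/\eta\rceil}$ contains an element with an eigenvalue of height at least $1$. So $h(S')\geq1$, and $S'$ is in setting (N).
\end{proof}

For case \eqref{it:real}, we need a lower bound for a height. As in Schinzel's theorem on totally real numbers \cite{Sch}, it comes from an algebraic number that would be small at every archimedean place.

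\begin{proof}[Proof of Theorem~\ref{th:main} in case \eqref{it:real}]
The group $\Gamma$ is absolutely irreducible and has algebraic traces, so its $\overline\Q$-span is isomorphic to $\Mat_n(\overline\Q)$. After conjugation, we may therefore assume that $K$ is a number field.

The function $g\mapsto\tr g-\tr g^{-1}$ is not identically zero on $\SL_n$, because $n\geq3$. It is a linear function of the pair formed by $g$ and its inverse transpose. So there is $g\in S^{2n^2}$ for which $\alpha=\tr g-\tr g^{-1}$ is non-zero.

Let $\tau_v$ be the maximum of $\bigl|\log|\lambda|_v\bigr|$ over the eigenvalues $\lambda$ of $g$, and put $\tau=\sum_vn_v\tau_v$. At a finite place, $|\alpha|_v\leq e^{\tau_v}$. At an archimedean place, the traces of the powers of $g$ are real, so its spectrum is invariant under complex conjugation. Hence $\alpha=\sum_\lambda(\lambda-1/\overline\lambda)$, and
\[|\alpha|_v\leq\sum_\lambda\bigl||\lambda|-|\lambda|^{-1}\bigr|\leq2n\tau_ve^{\tau_v}.\]
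By the product formula and the concavity of the logarithm,
\[0\leq\tau+\sum_{v\mid\infty}n_v\log(2n\tau_v)\leq\tau+\log(2n\tau).\]
This forces $\tau\geq1/4n$. The set $S'=S^{8n^3}$ contains $g^{\pm4n}$, so $h(S')\geq4n\tau\geq1$. Thus $S'$ is in setting (N), and Theorem~\ref{th:settings} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:escape}]
By Theorem~\ref{th:main} and Lemma~\ref{le:free}, $\kappa(S)\geq n^{-C}$. Also $\dim G\leq n^2$. Part (a) follows from Proposition~\ref{pr:actions}. Part (b) follows from (D2) and Proposition~\ref{pr:escape}.
\end{proof}

\section{Concluding remarks}\label{se:concl}

\subsection{A polynomial loss is necessary}\label{se:sharp}
The following familiar generating sets show that the exponent in Theorem~\ref{th:main} is at least $1$.

Let $n\geq3$ be odd, and write $x_{ij}(a)$ for the elementary matrices. Let $c$ be the cyclic permutation matrix with $c^{-i}x_{12}(a)c^i=x_{i+1,i+2}(a)$ for $0\leq i\leq n-2$. The set $S=\{e,c^{\pm1},x_{12}(\pm1)\}$ generates $\SL_n(\Z)$. In characteristic $p$, adding $x_{12}(\pm t)$ gives a generating set of $\SL_n(\F_p[t])$.

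The group of upper unitriangular matrices is nilpotent, and so it is amenable. It therefore carries a probability measure $\nu_0$ that is as nearly invariant as we like under the finitely many elements $x_{i+1,i+2}(a)$ that occur. The measure
\[\nu=\frac1{n-1}\sum_{i=0}^{n-2}c^i\nu_0\]
is then nearly invariant under the $x_{12}(a)$, and $\|c\nu-\nu\|_1\leq2/(n-1)$. So $\kappa(S)\leq2/(n-1)$. By Lemma~\ref{le:free}, $S^k$ contains no free pair for $k<(n-1)/2$.

\subsection{Other fields}\label{se:left}
Over number fields we have treated only groups that are Zariski-dense in $\SL_n$. For these, Theorem~\ref{th:height} shows that one thing is missing: a word of polynomial length with an eigenvalue of height at least $n^{-O(1)}$. In other words, what remains is a polynomial form of Breuillard's height gap theorem. Our argument for totally real traces uses the fact that $\SL_n(\mathbb R)$ is not self-dual while its compact subgroups are. It does not apply to subgroups of $\SU(p,q)$, and it has no analogue for the orthogonal and symplectic groups.

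Over a finite field, Theorem~\ref{th:main} has no content. It gives information on $\SL_n(\F_q)$ only for generating sets that lift to small matrices over a global field, and only while products of the lifts remain distinct after reduction. Whether \eqref{eq:esc} holds with $k$ polynomial in $n$ and $D$ for all generating sets of $\SL_n(\F_q)$ is not decided here.

\begin{thebibliography}{99}

\bibitem{BDH21} J.~Bajpai, D.~Dona and H.~A. Helfgott, {\em Growth estimates and diameter bounds for untwisted classical groups}, arXiv:2110.02942.

\bibitem{BDH} J.~Bajpai, D.~Dona and H.~A. Helfgott, {\em New dimensional estimates for subvarieties of linear algebraic groups}, arXiv:2308.09197.

\bibitem{BB1} O.~Becker and E.~Breuillard, {\em Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, preprint.

\bibitem{BB2} O.~Becker and E.~Breuillard, {\em Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

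\bibitem{BoG} E.~Bombieri and W.~Gubler, {\em Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BP} E.~Bombieri and J.~Pila, {\em The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{Br08} E.~Breuillard, {\em A strong Tits alternative}, arXiv:0804.1395.

\bibitem{Br11} E.~Breuillard, {\em A height gap theorem for finite subsets of $GL_d(\overline{\mathbb Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

\bibitem{BG03} E.~Breuillard and T.~Gelander, {\em On dense free subgroups of Lie groups}, J. Algebra 261 (2003), 448--467.

\bibitem{BG08} E.~Breuillard and T.~Gelander, {\em Uniform independence in linear groups}, Invent. Math. 173 (2008), 225--263.

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, {\em Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem{BH} M.~Bridson and A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

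\bibitem{BT} F.~Bruhat and J.~Tits, {\em Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES 41 (1972), 5--251.

\bibitem{CHL} L.~Chen, S.~Hurtado and H.~Lee, {\em A height gap in $GL_m(\overline{\mathbb Q})$ and almost laws}, preprint, 2021.

\bibitem{EMO} A.~Eskin, S.~Mozes and H.~Oh, {\em On uniform exponential growth for linear groups}, Invent. Math. 160 (2005), 1--30.

\bibitem{Fur} H.~Furstenberg, {\em Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

\bibitem{GH} R.~Grigorchuk and P.~de la Harpe, {\em Limit behaviour of exponential growth rates for finitely generated groups}, in Essays on geometry and related topics, Monogr. Enseign. Math. 38 (2001), 351--370.

\bibitem{HS} J.~Heintz and C.-P. Schnorr, {\em Testing polynomials which are easy to compute}, Proc. 12th ACM Symposium on Theory of Computing (1980), 262--272.

\bibitem{Hel08} H.~A. Helfgott, {\em Growth and generation in $\mathrm{SL}_2(\mathbb Z/p\mathbb Z)$}, Ann. of Math. 167 (2008), 601--623.

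\bibitem{PS} L.~Pyber and E.~Szab\'o, {\em Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

\bibitem{SS} R.~Sauer and E.~Schesler, {\em Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem{Sch} A.~Schinzel, {\em On the product of the conjugates outside the unit circle of an algebraic number}, Acta Arith. 24 (1973), 385--399.

\bibitem{Tits} J.~Tits, {\em Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\end{thebibliography}
\end{document}
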